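\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\di}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\lip}{\mathrm{Lip}}
\newcommand{\CC}{\mathcal C}
\newcommand{\NN}{\mathcal N}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}

\title{\textbf{A splitting theorem without energy growth\\ for stable solutions on three-manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a complete $3$-manifold with non-negative Ricci curvature splits off a line as soon as it carries a non-constant stable solution of the Allen--Cahn equation, and that the solution is then one-dimensional. The same holds for a general class of equations $-\Delta u=f(u)$ with non-degenerate wells. Nothing is assumed on the energy growth, and the manifold may have unbounded curvature and be collapsed. We also show that the statement fails in every dimension $m\ge4$, where the energy condition in the splitting theorem of Farina, Mari and Valdinoci is sharp in the power of the logarithm.
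\end{abstract}

\section*{Introduction and main results}

Let $(M^m,\langle\,,\rangle)$ be a complete, connected Riemannian manifold without boundary and with $\Ric\ge0$. This paper is about solutions of
\begin{equation}\label{eq}
-\Delta u=f(u)\qquad\text{on }M
\end{equation}
that are stable, namely $\int f'(u)\phi^2\le\int|\nabla\phi|^2$ for all $\phi\in\lip_c(M)$. Farina, Mari and Valdinoci \cite[Theorem 1]{FMV} showed that a non-constant stable solution forces $M=N\times\R$ and depends only on the $\R$-variable, provided that $M$ is parabolic and $\nabla u$ is bounded, or that
\begin{equation}\label{growth}
\int_{B_R}|\nabla u|^2\di x=o(R^2\log R)\qquad\text{as }R\to+\infty .
\end{equation}
For bounded solutions, these requirements are automatic on surfaces. When $m=3$ the a priori bound is of order $R^3$. On the other hand, the theorem of Schoen and Yau \cite{SY} on stable minimal surfaces in $3$-manifolds with $\Ric\ge0$ needs no area bound. Our main result removes both growth conditions in dimension three, for equations with non-degenerate wells.

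\begin{theorem}\label{main}
Let $M$ be a complete, connected $3$-manifold without boundary, with $\Ric\ge0$. Let $f\in C^\infty(\R)$, and let $u$ be a bounded, non-constant, stable solution of \eqref{eq}. Assume that either
\begin{itemize}
\item[(i)] $a=\inf_Mu$ and $b=\sup_Mu$ are simple zeros of $f$, or
\item[(ii)] $u$ takes values in an interval $[a,b]$ in which $f$ has exactly three zeros $a<c<b$, with $f'(a),f'(b)<0<f'(c)$ and $\int_a^bf=0$.
\end{itemize}
Then,
\begin{itemize}
\item[-] $M$ is a Riemannian product $N\times\R$, where $N$ is a complete surface with non-negative curvature;
\item[-] $u=q(t)$, where $t$ is the coordinate on $\R$, $q'>0$ and $q''=-f(q)$.
\end{itemize}
In particular, $\int_{B_R}|\nabla u|^2\di x=O(R^2)$.
\end{theorem}

Note that (i) puts no condition on $f$ between $a$ and $b$. The dimension cannot be raised:

\begin{theorem}\label{example}
For every $m\ge4$ and $\eps>0$, there are a complete metric on $\R^m$ with $\Ric>0$, a Killing field $X$ and a solution of $-\Delta u=u-u^3$ such that $\langle\nabla u,X\rangle>0$ and
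$$
\int_{B_R}|\nabla u|^2\di x=O(R^2\log^{1+\eps}R)\qquad\text{as }R\to+\infty .
$$
In particular, $u$ is stable and non-constant, and the manifold does not split.
\end{theorem}

For the Allen--Cahn equation, this settles the question in every dimension.

\begin{corollary}\label{cor}
Let $m\ge2$. The following statement is true if and only if $m\le3$: whenever a complete $M^m$ with $\Ric\ge0$ has a non-constant stable solution of $-\Delta u=u-u^3$, then $M=N\times\R$ and $u=\tanh(t/\sqrt2)$. The same equivalence holds with ``stable'' replaced by ``$\langle\nabla u,X\rangle>0$ for some Killing field $X$''.
\end{corollary}

\begin{remark}
For the Allen--Cahn equation on $M=\R^3$, Theorem \ref{main} is the stable De Giorgi conjecture. It was recently proved by Liu, Luo, Wang, Wei, Wei and Wu \cite{LLW} and by Chan, Fern\'andez-Real, Figalli, Florit-Simon and Serra \cite{CFFFS}, and the preprint \cite{OAI} reaches $\R^7$. By Theorem \ref{example}, the Riemannian threshold is lower than the Euclidean one. The proofs in \cite{LLW,CFFFS} rest on the estimates of Wang and Wei \cite{WW}, which need uniform local control of the metric, and this is not provided by $\Ric\ge0$. We use none of these results.
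\end{remark}

Our overall scheme is the one devised by Chan, Fern\'andez-Real, Figalli and Serra \cite{CFFS} for a free boundary problem, and followed in \cite{LLW,CFFFS}. One singles out the balls where $u$ is far from one-dimensional, bounds the area of the interface around them in the manner of Pogorelov \cite{Po}, and concludes by a logarithmic cutoff. The Modica defect $e$ below, with its equation and its weak Harnack inequality, is also used in \cite{LLW}.

Two ingredients replace the regularity theory. The first is Lemma \ref{ext}: testing stability with a suitable $1$-form, we show that different sheets of the interface can be decoupled at the cost of a factor close to $2$. The second is to work on all the level sets at once, and to compare their intrinsic distances with the ambient one. Here we borrow an idea from the slicing theorem of Cheeger and Naber \cite{CN}.

The non-degeneracy of the wells is essential to our proof, and we leave open the following
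\begin{quote}
\textbf{problem:} does Theorem \ref{main} hold without (i) and (ii)? For $M=\R^3$, this is a case of a conjecture of Dancer \cite{Da}.
\end{quote}

\section*{Setting and notations}

Except in the Appendix, $M,f,u$ are as in Theorem \ref{main}. The letters $C,c$ denote positive constants that may change from line to line, and $\fint$ is the mean value. Unless otherwise indicated, integrals are with respect to the volume $\di x$, or to the area on surfaces. We use the following known consequences of $\Ric\ge0$ and $m=3$.
\begin{itemize}
\item[(F1)] (Bishop--Gromov) $r^{-3}\vol(B_r(x))$ is non-increasing in $r$.
\item[(F2)] (\cite{Bu}) $\fint_{B_r}|g-\fint_{B_r}g|^k\le Cr^k\fint_{B_r}|\nabla g|^k$ on every ball, for $k=1,2$.
\item[(F3)] (\cite[Theorem 2.11]{CC}) Let $A,A'\subseteq B_r(x)$ and $g\ge0$. The mean over $(y,y')\in A\times A'$ of the integral of $g$ along a minimizing geodesic from $y$ to $y'$ is at most $Cr\big(\vol(A)^{-1}+\vol(A')^{-1}\big)\int_{B_{2r}(x)}g$.
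\item[(F4)] (Moser iteration, see \cite{SC}) Let $\mathcal L=\Delta+\langle X,\nabla\cdot\rangle+k$ and $g\ge0$ on $B_{2r}$. Then $\sup_{B_r}g\le C\fint_{B_{2r}}g$ if $\mathcal Lg\ge0$; $(\fint_{B_r}g^2)^{1/2}\le C\inf_{B_r}g$ if $\mathcal Lg\le0$; and $\sup_{B_r}g\le C\inf_{B_r}g$ if $\mathcal Lg=0$. Here $C$ depends on a bound for $r|X|+r^2|k|$. The exponent $2$ is allowed since $2<m/(m-2)$.
\item[(F5)] (\cite{CY}) If $w>0$ and $\Delta w=kw$ on $M$, with $k$ and $\nabla k$ bounded, then $\nabla\log w$ is bounded.
\item[(F6)] (Modica's estimate; \cite{RR} and \cite[Propositions 2 and 3]{FO}) If $W'=-f$, then $\frac12|\nabla u|^2\le W(u)-\inf_MW(u)$, and $W>\inf_MW(u)$ on $(\inf u,\sup u)$. This holds for bounded non-constant solutions in any dimension.
\end{itemize}

Where $\nabla u\ne0$, let $\nu=\nabla u/|\nabla u|$. Let $II$, $\nabla_T$ and $K$ be the second fundamental form, the gradient and the Gaussian curvature of the level set, and put
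$$
V=|II|^2+\big|\nabla_T\log|\nabla u|\big|^2+\Ric(\nu,\nu).
$$
Set $V=0$ at critical points. If $g=G(u)$ with $G'>0$, writing $\nabla\di g$ in a frame adapted to the level set gives
\begin{equation}\label{V}
V|\nabla g|^2=|\nabla\di g|^2-\big|\nabla|\nabla g|\big|^2+\Ric(\nabla g,\nabla g),\qquad
|\nabla\di g-\Delta g\,\nu\otimes\nu|^2\le3V|\nabla g|^2 .
\end{equation}
On the critical set, $\nabla\di g=0$ almost everywhere. If $e_1,e_2,\nu$ are orthonormal, the Gauss equation reads
$$
2K=\Ric(e_1,e_1)+\Ric(e_2,e_2)-\Ric(\nu,\nu)+2\det II ,
$$
whence
\begin{equation}\label{gauss}
K^-\le V/2 .
\end{equation}

\section*{Preliminary estimates}

Let $W$ be the primitive of $-f$ with $\min_{[a,b]}W=0$, and set $P=W(u)-\frac12|\nabla u|^2$. By (F6), $P\ge0$ and $\nabla u$ is bounded. Moreover $W>0$ on $(a,b)$, by (F6) in case (i) and by inspection in case (ii). The strong maximum principle gives $a<u<b$.

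\begin{lemma}\label{red}
We have $W(a)=W(b)=0$ and $W''(a),W''(b)>0$. Moreover, for each $\eps>0$,
\begin{equation}\label{Pbig}
\int_{\{P\ge\eps\}}\phi^2\le C_\eps\int W(u)|\nabla\phi|^2\qquad\forall\,\phi\in\lip_c(M).
\end{equation}
\end{lemma}

\begin{proof}
By stability there is $w>0$ with $\Delta w+f'(u)w=0$, and by \cite[Proposition 16]{FMV}
$$
\int V|\nabla u|^2\phi^2+\int w^2\Big|\nabla\frac{\phi|\nabla u|}{w}\Big|^2\le\int|\nabla u|^2|\nabla\phi|^2 .
$$
By \eqref{V}, $|\nabla P|^2\le3V|\nabla u|^4$ and $|f(u)|\le\big|\nabla|\nabla u|\big|+\sqrt{3V}|\nabla u|$ almost everywhere. With $C_0=\sup|\nabla\log w|$, which is finite by (F5), we obtain
\begin{equation}\label{DP}
\int\Big[|\nabla P|^2+\big(|f(u)|-C_0|\nabla u|\big)_+^2\Big]\phi^2\le C\int|\nabla u|^2|\nabla\phi|^2 .
\end{equation}
In particular, $\fint_{B_R(x)}|\nabla P|^2\le CR^{-2}$ on every ball.

The critical values of $W|_{[a,b]}$ form a compact null set. Let $I$ be a compact interval that avoids them, and let $\chi$ be a cutoff, equal to $1$ on $I$, whose support avoids them too. Where $\chi(P)\neq0$ we have $|\nabla u|+|f(u)|\ge c$, and so, for large $\lambda$,
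$$
1\le\lambda|\nabla u|^2-f(u)+\lambda\big(|f(u)|-C_0|\nabla u|\big)_+^2 .
$$
The first two terms add up to $\exp(-\lambda u)\diver(\exp(\lambda u)\nabla u)$. We multiply by $\exp(\lambda u)\chi(P)^2\phi^2$, integrate by parts, and use Young's inequality and \eqref{DP}. This gives $\int\chi(P)^2\phi^2\le C\int|\nabla\phi|^2$, so that
\begin{equation}\label{thin}
\vol\big(\{P\in I\}\cap B_R(x)\big)\le CR^{-2}\vol(B_R(x))\qquad\text{for all }x,R .
\end{equation}
We claim that $W(a)=W(b)=0$, and that for each $\eps>0$ there is $R$ such that $P\le\eps/2$ on at least half of every ball of radius $R$.

In case (i), let $\beta$ be continuous, affine on $I$, zero on its left and one on its right. By \eqref{thin} and the Cauchy--Schwarz inequality, $\fint_{B_R(x)}|\nabla\beta(P)|\le CR^{-2}$. By (F2), the means of $\beta(P)$ on two balls $B_R(x)\subseteq B_{2R}(x')$ differ by at most $C/R$. Hence there is a constant $\beta_\infty$ with
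$$
\fint_{B_R(x)}|\beta(P)-\beta_\infty|\le C/R\qquad\text{for all }x,R .
$$
Let $u(x_k)\to b$. Since $|\Delta(b-u)|\le C(b-u)$, the Harnack and Caccioppoli inequalities give $\fint_{B_R(x_k)}|P-W(b)|\to0$ for each $R$. Thus $\beta_\infty=\beta(W(b))$, and likewise $\beta_\infty=\beta(W(a))$. No admissible $I$ can then lie between $W(a)$ and $W(b)$, so these values coincide, and they are zero. Choosing $I\subset(0,\eps/2)$ we get $\beta_\infty=0$, which proves the claim.

In case (ii), $W(a)=W(b)=0$ by assumption, and the only positive critical value is $W(c)$. Where $P$ is close to $W(c)$, $u$ is close to $c$, so $f'(u)\ge f'(c)/2$. Testing stability with $\chi(P)\phi$, for $\chi$ supported near $W(c)$, and using \eqref{DP}, we see that \eqref{thin} also holds for a small interval around $W(c)$. The claim follows.

As $a,b$ are simple zeros of $f$, we get $W''(a),W''(b)>0$. Finally, $g=(P-\eps/2)_+\phi$ vanishes on half of every ball of radius $R$. By (F2) and a covering, $\int g^2\le C\int|\nabla g|^2$. Now \eqref{Pbig} follows from \eqref{DP} and $|\nabla u|^2+P^2\le CW(u)$.
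\end{proof}

By the lemma, $\sqrt{2W}$ is smooth on $[a,b]$ with simple zeros at the endpoints. Let $q:\R\to(a,b)$ solve $q'=\sqrt{2W(q)}$, and put $p=q'$, $\ell=\log p$. Then $p$ decays exponentially, $\ell'$ has finite non-zero limits at $\pm\infty$, and $|\ell''|\le Cp$. We define functions $z,s,e$ on $M$ by
$$
u=q(z),\qquad s=|\nabla z|,\qquad e=1-s^2,
$$
and we set $\Sigma_t=\{z=t\}$. Functions of one variable, such as $p$ and $\ell$, will be tacitly composed with $z$. Since $2P=p^2e$, we have $s,e\in[0,1]$. Let
$$
\di\mu=p^2\di x,\qquad\Delta_\mu=\Delta+2\ell'\langle\nabla z,\nabla\cdot\rangle,\qquad E(\phi)=\int|\nabla\phi|^2\di\mu .
$$
The equation for $u$ and Bochner's formula become
\begin{equation}\label{boch}
\Delta z=\ell'e,\qquad-\tfrac12\Delta_\mu e=Q+\ell''s^2e,\quad\text{where } Q=|\nabla\di z|^2+\Ric(\nabla z,\nabla z).
\end{equation}
Computing $\Delta_\mu\sqrt{s^2+\eps}$, using \eqref{V} and letting $\eps\to0$, we deduce
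\begin{equation}\label{kato}
\Delta_\mu s\ge Vs+\ell''se\qquad\text{weakly.}
\end{equation}
Since $(-\Delta+W''(u))p=p\,\ell''e$, stability tested with $p\phi$ reads
\begin{equation}\label{stab}
-\int\ell''e\,\phi^2\di\mu\le E(\phi).
\end{equation}
Our goal is to show that $e\equiv0$. We first collect some local estimates.

\begin{lemma}\label{loc}
The following hold for every $x\in M$, with constants independent of $x$.
\begin{itemize}
\item[(a)] For $r\ge1$,
$$
\Big(\fint_{B_r(x)}e^2\Big)^{1/2}+\fint_{B_r(x)}\big(|\nabla s|+Vs+|\nabla\di z|^2\big)\le C_r\inf_{B_r(x)}e .
$$
\item[(b)] If $t$ is a regular value of $z$, then $\int_{\Sigma_t\cap B_r(x)}s\le C(1+r^{-1})\vol(B_r(x))$.
\item[(c)] If $B_{4r}(x)$ does not meet $\Sigma_t$, then $\fint_{B_r(x)}s\le C\big(|z(x)-t|/r+r\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The function $g=1-s$ satisfies $g\le e\le2g$ and, by \eqref{kato}, $-\Delta_\mu g+Cg\ge Vs$. The $L^2$ bound is (F4), and it allows us to assume $g>0$. Let $\chi$ be a cutoff between $B_r$ and $B_{2r}$. Testing with $g^{-1/2}\chi^2$ gives $\fint_{B_r}g^{-3/2}|\nabla g|^2\le C_r\fint_{B_{2r}}g^{1/2}$, and the bound for $\nabla s$ follows by Cauchy--Schwarz. Testing with $\chi$ we then bound $Vs$. Lastly, $|\nabla\di z|^2\le C(Vs^2+e^2)$ by \eqref{V}.

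(b) Apply the divergence theorem to $\chi\nabla z$ on $\{z<t\}$.

(c) The function $g=|z-t|+r^2$ satisfies $|\Delta g|\le Cr^{-2}g$ on $B_{4r}(x)$. Apply the Harnack and Caccioppoli inequalities.
\end{proof}

The coefficient $\ell''$ in \eqref{stab} may change sign. Nevertheless, stability controls $e$ linearly.

\begin{lemma}\label{crude}
For every $\phi\in\lip_c(M)$, $\ \int(Q+e^2+p^{1/2}e)\phi^2\di\mu\le CE(\phi)$.
\end{lemma}

\begin{proof}
For $\theta=\theta(z)$ we have $\Delta_\mu\theta=\theta''s^2+\ell'\theta'(1+s^2)$. Testing \eqref{boch} with $\theta\phi^2$ therefore gives
\begin{multline}\label{theta}
\int\Big[Q\theta+\frac e2(\theta'+2\ell'\theta)'-\frac{e^2}2(\theta''+\ell'\theta'+2\ell''\theta)\Big]\phi^2\di\mu\\
=\int\phi\,\langle\theta\nabla e-e\nabla\theta,\nabla\phi\rangle\di\mu .
\end{multline}
Note that $|\nabla e|^2\le4Q$. Also $e^2\le C(Q+pe^2)$, because $\Delta z=\ell'e$ and $|\ell'|\ge c$ for large $|z|$. With $\theta=1$, \eqref{theta} and \eqref{stab} yield
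$$
\int(Q+e^2)\phi^2\di\mu\le CE(\phi)+C\int pe^2\phi^2\di\mu .
$$
Next, let $g$ be the primitive of $p^{1/2}$ with $\int_\R gp^2=0$, and let $\theta(t)=p(t)^{-2}\int_t^\infty gp^2$. Then $\theta'+2\ell'\theta=-g$, and $\theta,\theta',\theta''$ are bounded. Now \eqref{theta} gives
$$
\int p^{1/2}e\,\phi^2\di\mu\le CE(\phi)+C\int(Q+e^2)\phi^2\di\mu .
$$
It remains to estimate $\int pe^2\phi^2\di\mu$. On $\{P<\eps\}$ we have $pe^2\le(2\eps)^{1/4}p^{1/2}e$, which is absorbed if $\eps$ is small. On $\{P\ge\eps\}$ we use \eqref{Pbig}.
\end{proof}

\section*{Confining stability to the transition layer}

The set $\{|z|\le T\}$ may consist of many nearby sheets, and we need test functions that take unrelated values on them. The next lemma shows that stability itself bounds the cost of interpolating between the sheets.

\begin{lemma}\label{ext}
Let $T$ be large, with $\pm T$ regular values of $z$. Then each $\vp\in C_c^\infty(M)$ agrees on $\{|z|\le T\}$ with a locally Lipschitz function $\phi\in L^2(\mu)$ such that
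$$
E(\phi)\le\frac52\int_{\{|z|\le T\}}|\nabla\vp|^2\di\mu+11\int_{\{T<|z|<2T\}}|\nabla\vp|^2\di\mu .
$$
\end{lemma}

\begin{proof}
We write the computations on $\Omega=\{z>T\}$. Those on $\{z<-T\}$ are symmetric, with $u-a$ in place of $b-u$. Put
$$
v=b-u,\qquad v_T=b-q(T),\qquad\tau=v/v_T\in(0,1),\qquad k=W''(b).
$$
As $T\to+\infty$, uniformly on $\Omega$,
\begin{equation}\label{asym}
\Delta v=f(u)\sim kv,\qquad W''(u)\sim k,\qquad|\nabla v|^2\le p^2\sim kv^2 .
\end{equation}
For $g\in C_c^\infty(\Omega)$ we have $\int v^2|\nabla g|^2=\int|\nabla(vg)|^2+\int g^2v\Delta v\ge\frac k2\int v^2g^2$. We can therefore solve
$$
\diver(v^2\nabla\phi)=0\quad\text{on }\Omega,\qquad\phi-\vp\in H_0^1(\Omega,v^2\di x),
$$
and $\phi$ is smooth up to $\partial\Omega$.

Let $G=v(1-\tau)$, and define a $1$-form by
$$
\xi=\phi\,\di u\quad\text{on }\{|z|\le T\},\qquad\xi=\phi\,\di u-G\,\di\phi\quad\text{on }\Omega .
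$$
On $\{z<-T\}$ the last term has the opposite sign. As $G=0$ on $\partial\Omega$, the form $\xi$ is locally Lipschitz. For $\chi\in C^\infty_c(M)$, stability tested with $|\chi\xi|$, Kato's inequality, the integrated Weitzenb\"ock formula and $\Ric\ge0$ give
\begin{equation}\label{hodge}
0\le\int\mathcal Q(\chi\xi),\qquad\text{where }\ \mathcal Q(\xi)=|\di\xi|^2+(\diver\xi)^2+W''(u)|\xi|^2 .
\end{equation}
On $\{|z|<T\}$, expanding the squares,
$$
\mathcal Q(\xi)=\diver Z+|\nabla u|^2|\nabla\phi|^2,\qquad Z=-f(u)\phi^2\nabla u .
$$
On $\Omega$, the equation for $\phi$ gives $\diver(G\nabla\phi)=-\langle\nabla v,\nabla\phi\rangle$. Hence $\diver\xi=-\phi f(u)$, while $\di\xi=2\tau\,\di v\wedge\di\phi$. With $Z=f(u)\phi(\phi\nabla v+2G\nabla\phi)$, and using \eqref{asym}, we find
\begin{align*}
\mathcal Q(\xi)&=\diver Z+4\tau^2|\di v\wedge\di\phi|^2+\big(W''(u)G^2-2f(u)G\big)|\nabla\phi|^2\\
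&\le\diver Z+\big(5\tau^2-1+o(1)\big)p^2|\nabla\phi|^2 .
\end{align*}
The field $Z$ is locally Lipschitz across $\{|z|=T\}$ and integrable on $M$, and $\xi,\di\xi,\diver\xi$ are in $L^2(M)$. So we can let $\chi\uparrow1$ in \eqref{hodge}, with $\|\nabla\chi\|_\infty\to0$, to obtain
\begin{equation}\label{tail}
(1-o(1))\int_{\{|z|>T\}}|\nabla\phi|^2\di\mu\le\int_{\{|z|\le T\}}|\nabla\vp|^2\di\mu+5\int_{\{|z|>T\}}\tau^2|\nabla\phi|^2\di\mu .
\end{equation}

To estimate the last term, let $S=\{T<z<2T\}$, $v_{2T}=b-q(2T)$ and $g=\phi-\vp$. On $S$ we have $\diver((v-v_{2T})\nabla v)\ge|\nabla v|^2$. Integrating against $g^2$ produces no boundary terms, and by Cauchy--Schwarz
$$
\int_Sg^2|\nabla v|^2\le4\int_Sv^2|\nabla g|^2 .
$$
Let $\psi=\log_+(v/v_{2T})/\log(v_T/v_{2T})$, so that $v|\nabla\psi|=o(1)|\nabla v|$. Testing the equation for $\phi$ with $\psi^2g$, we get
$$
\int_S\psi^2v^2|\nabla\phi|^2\le2\int_Sv^2|\nabla\vp|^2+8\int_Sg^2v^2|\nabla\psi|^2\le2\int_Sv^2|\nabla\vp|^2+o(1)\int_Sv^2|\nabla g|^2 .
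$$
By convexity of the exponential, $\tau\le\psi+v_{2T}/v_T=\psi+o(1)$. Thus
$$
\int_\Omega\tau^2|\nabla\phi|^2\di\mu\le(2+o(1))\int_S|\nabla\vp|^2\di\mu+o(1)\int_\Omega|\nabla\phi|^2\di\mu .
$$
None of the $o(1)$ terms depends on $\vp$, so inserting this into \eqref{tail} proves the lemma.
\end{proof}

We deduce two inequalities that only involve a neighbourhood of the interface.

\begin{proposition}\label{layer}
There exist an arbitrarily large $T$ and bounded functions $\omega_1,\omega_2\ge0$, supported in $[-T,T]$ and $[-2T,2T]$ respectively, with $\int_\R\omega_1=1$ and $\int_\R\omega_2\le3$, such that for all $\vp\in\lip_c(M)$
\begin{align}
\int_{\{|z|\le T\}}e\,\vp^2&\le C\int_{\{|z|<2T\}}|\nabla\vp|^2,\label{P1}\\
\int\omega_1(z)Vs\,\vp^2&\le\int\omega_2(z)|\nabla\vp|^2+C\int_{\{|z|\le T\}}\big(e^2\vp^2+|\nabla s||\vp||\nabla\vp|\big).\label{P2}
\end{align}
\end{proposition}

\begin{proof}
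We may assume that $\vp$ is smooth. Let $\phi$ be given by Lemma \ref{ext}. By a cutoff argument, \eqref{stab} and Lemma \ref{crude} apply to $\phi$, and \eqref{P1} follows.

For small $\alpha>0$, let $\theta=(p/\max p)^\alpha$. Testing \eqref{kato} with $\theta\phi^2$, again through cutoffs, gives
\begin{multline*}
\int Vs\,\theta\phi^2\di\mu\le-\int\Big[\ell''se\,\theta\phi^2+2\theta\phi\langle\nabla s,\nabla\phi\rangle\\
+(1-s)\big(\phi^2\Delta_\mu\theta+2\phi\langle\nabla\theta,\nabla\phi\rangle\big)\Big]\di\mu .
\end{multline*}
With $C$ independent of $\alpha$ and $T$,
$$
\Delta_\mu\theta\ge-C\alpha p,\qquad|\nabla\theta|\le C\alpha,\qquad-\ell''se\,\theta\le-\ell''e+Cpe^2+C\alpha p^{1/2}e .
$$
Take $T$ so large that $p,\theta\le\alpha$ for $|z|>T$. Since $1-s\le e$ and $|\nabla s|^2\le Q$, \eqref{stab} and Lemma \ref{crude} yield
$$
\int Vs\,\theta\phi^2\di\mu\le(1+C\alpha)E(\phi)+C\int_{\{|z|\le T\}}\big(e^2\vp^2+|\nabla s||\vp||\nabla\vp|\big).
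$$
We bound $E(\phi)$ by Lemma \ref{ext} and divide by $\int_{-T}^T\theta p^2$. This gives \eqref{P2}, with $\int\omega_2\to5/2$ as $\alpha\to0$ and $T\to+\infty$.
\end{proof}

\section*{Intrinsic geometry of the level sets}

Without curvature bounds, a level set can be irregular at small scales even where $e$ is small on average. The next lemma gives an integral condition under which its intrinsic distance is still close to the ambient one.

\begin{lemma}\label{paths}
There is $\delta_0\in(0,1/2)$ with the following property. Let $r_0\le\delta_0$, $U=B_{30r_0}(x_0)$ and $t\in\R$ satisfy $\fint_Ue\le\delta_0$ and
\begin{equation}\label{maxf}
\int_{U\cap\{|z-t|\le\varrho\}}Vs\le\delta_0\,\varrho\,r_0^{-3}\vol(U)\qquad\forall\,\varrho>0 .
\end{equation}
Then any $x,x'\in\Sigma_t\cap B_{3r_0}(x_0)$ with $\dist(x,x')\le r_0$ are joined by a curve in $\Sigma_t$ of length at most $\dist(x,x')+r_0/200$.
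\end{lemma}

\begin{proof}
Throughout, $r$ is of the form $2^kr_0$ with $k\in\mathbb Z$, and constants are independent of $\delta_0$. For $y\in\Sigma_t\cap B_{10r_0}(x_0)$, put
$$
\bar s(r)=\fint_{B_r(y)}s,\qquad\beta(r)^2=r^2\fint_{B_r(y)}\big(1+|\nabla\di z|^2\big)\le Cr^2\fint_{B_r(y)}(1+Vs^2).
$$

\noindent\textbf{Step 1: $z$ does not degenerate.} We claim that, for $r\le8r_0$,
\begin{equation}\label{nondeg}
\bar s(r)\ge c\,(r/r_0)^{1/4},\qquad\beta(r)\le C\sqrt{\delta_0}\,\bar s(r).
\end{equation}
Let $\sigma=\sup_{B_r(y)}s$. Then $B_r(y)\subseteq\{|z-t|\le\sigma r\}$, and $\sigma\le C\bar s(2r)$ by \eqref{kato} and (F4). By (F1),
\begin{equation}\label{BG}
r_0^{-3}\vol(U)\le Cr^{-3}\vol(B_r(y)).
\end{equation}
Hence \eqref{maxf} gives $\beta(r)\le C\sqrt{\delta_0}\,\bar s(2r)+Cr$.

The inequality $\bar s(r)\ge2^{-1/4}\bar s(2r)$ holds for $r=8r_0$, because $\bar s(8r_0)\ge1-C\delta_0$. Suppose that it holds for all radii from $8r_0$ down to $r$. Then the first bound in \eqref{nondeg} follows. It gives $r\le C\delta_0\bar s(r)$, and hence the second bound. By (F2), $\bar s(r/2)\ge\bar s(r)-C\beta(r)\ge2^{-1/4}\bar s(r)$ if $\delta_0$ is small. The claim follows by induction.

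\smallskip
\noindent\textbf{Step 2: trisection.} Let $y'\in\Sigma_t$ with $\dist(y,y')\le r\le r_0$. Write $\bar s=\bar s(8r)$, $\beta=\beta(8r)$ and $\vartheta=(\beta/\bar s)^{1/4}\le C\delta_0^{1/8}$. By (F3), some minimizing geodesic $\gamma$ from $B_{\vartheta r}(y)$ to $B_{\vartheta r}(y')$ has
$$
\int_\gamma|\nabla\di z|\le C\vartheta^{-3}\beta=C\vartheta\bar s .
$$
Since $s\le C\bar s$ on $B_{4r}(y)$, the bound $|z-t|\le C\vartheta\bar sr$ holds at the endpoints of $\gamma$, and therefore along all of $\gamma$.

Let $y''\in\gamma$ and $\varrho=\lambda\vartheta r$, with $1\le\lambda\le1/\vartheta$. By (F1) and (F2), $\fint_{B_\varrho(y'')}s\ge\bar s-C\vartheta^{-3}\beta\ge\bar s/2$. If $B_{4\varrho}(y'')$ missed $\Sigma_t$, then Lemma \ref{loc}(c) and $\varrho\le\beta$ would give $\bar s/2\le C(\lambda^{-1}+\sqrt{\delta_0})\bar s$. This is false for a large constant $\lambda$ and small $\delta_0$. So $\gamma$ lies within $C\vartheta r$ of $\Sigma_t$. We can thus insert two points of $\Sigma_t$ between $y$ and $y'$ in such a way that each of the three steps has length at most $\frac13\dist(y,y')+C\vartheta r\le r/2$.

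\smallskip
\noindent\textbf{Step 3: iteration.} Consider a chain $x=y_0,\dots,y_n=x'$ in $\Sigma_t$, with steps at most $r\le r_0$ and total length at most $2r_0$. Deleting points does not increase the length, so we may assume that non-consecutive points are more than $r$ apart. Then $n\le5r_0/r$, and the balls $B_{8r}(y_i)\subseteq U\cap\{|z-t|\le8r\}$ have bounded overlap. Let $\beta_i,\vartheta_i$ be the quantities of Step 2 at $y_i$. By \eqref{BG} and \eqref{maxf},
$$
\sum_i\beta_i^2\le Cnr^2+C\delta_0\le C\delta_0 ,
$$
and so $\sum_i\vartheta_i^8\le C\delta_0(r_0/r)^{1/2}$ by \eqref{nondeg}. Trisecting each step gives a chain with steps at most $r/2$. By H\"older's inequality, the length increases by at most
$$
Cr\sum_i\vartheta_i\le Cr\,n^{7/8}\delta_0^{1/8}(r_0/r)^{1/16}\le C\delta_0^{1/8}r_0\,(r/r_0)^{1/16}.
$$
For small $\delta_0$, the sum of these increments over $r=r_0,r_0/2,\dots$ is less than $r_0/200$. We can then iterate indefinitely, starting from the chain $x,x'$. The corresponding broken geodesics subconverge to the required curve.
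\end{proof}

We also need a version of Pogorelov's argument \cite{Po}. Its source term is an area instead of an Euler characteristic, which matters when $M$ is collapsed. For $R\ge12$, set
$$
\eta_R(r)=(1+r/R)^{-4},\qquad\eta_R(+\infty)=\eta_R'(+\infty)=0 .
$$

\begin{lemma}\label{needle}
Let $\Sigma$ be a complete, possibly disconnected surface, $Z\subset\Sigma$ a locally finite set, and $D=\min_{y\in Z}\big(c_y+\dist_\Sigma(\cdot,y)\big)$ with $c_y\ge0$. Let $\zeta>0$ be continuous, with $\zeta(x)^2\le\lambda\zeta(x')^2$ whenever $\dist_\Sigma(x,x')\le2\Lambda$. Then, for $\eta=\eta_R$,
$$
\int_{\{D<2\Lambda\}}\eta'(D)^2\zeta^2\le\frac\lambda4\int_\Sigma K^-\eta(D)^2\zeta^2+2\lambda\int_{\{\dist_\Sigma(\cdot,Z)<1\}}\eta(D)^2\zeta^2 .
$$
\end{lemma}

\begin{proof}
Enumerate $Z$, and assign each point of $\{D<2\Lambda\}$ to the first $y$ that realizes the minimum. The resulting cells are disjoint, and each is star-shaped about its $y$. In polar coordinates at $y$, a ray stays in the cell and minimizes for $r$ in some interval $(0,r_1)$. There $D=c_y+r$, and the area element $J>0$ solves $J''=-KJ$, $J(0)=0$. The function $J(r)-\int_0^r(r-\tau)K^-J\,\di\tau$ is concave and vanishes at $0$, so its quotient by $r$ is non-increasing. Consequently
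$$
J(r)\le2r\int_0^1J+\int_0^r(r-\tau)K^-J\,\di\tau\qquad\text{for }1\le r<r_1 .
$$
From $(\eta^2)''\ge4\eta'^2$ we get $\int_\tau^\infty(r-\tau)\eta'(c_y+r)^2\di r\le\frac14\eta(c_y+\tau)^2$. Moreover, $\eta'^2\le\eta^2$ and $\eta(c_y)^2\le2\eta(c_y+1)^2$. By Fubini's theorem,
$$
\int_0^{r_1}\eta'(D)^2J\le\frac14\int_0^{r_1}K^-\eta(D)^2J+2\int_0^{\min\{1,r_1\}}\eta(D)^2J .
$$
Inserting $\zeta^2$ costs a factor $\lambda$. We conclude by integrating in the angle and summing over $y$.
\end{proof}

\section*{Quadratic growth and the splitting}

In this section we suppose that $e\not\equiv0$, and we reach a contradiction. By Lemma \ref{loc}(a), $e>0$. Fix $T,\omega_1,\omega_2$ as in Proposition \ref{layer}, with $T$ large and $\CC=\{|z|<2T\}\neq\emptyset$.

By Lemma \ref{loc}(c) there is $C_1\ge4$ such that, if $\varsigma\le C_1^{-2}$ and the mean of $e$ on $B_{C_1\varsigma/4}(y)$ is at most $1/2$, then
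\begin{equation}\label{open}
|z(y)-t|\le\varsigma\quad\Longrightarrow\quad\dist(y,\Sigma_t)<C_1\varsigma .
\end{equation}
Next, we fix $R_0\ge1$ such that, for each $x\in\CC$,
\begin{itemize}
\item[(G1)] $B_{R_0}(x)$ contains a unit ball on which $|z|\le T$;
\item[(G2)] if the mean of $e$ is at most $1/2$ on all the balls of radius $1/(4C_1)$ centered in $B_{R_0}(x)$, then $B_{R_0}(x)$ contains a unit ball on which $z>T+1$ and one on which $z<-T-1$.
\end{itemize}
Property (G2) follows by iterating \eqref{open}. For (G1), suppose that $z>T-1$ on $B_r(x)$. Then $v=b-u$ satisfies $\Delta v\ge3c^2v$ there. Comparison with the supersolution $\cosh(c\,\dist(\cdot,x))$ gives $b-q(2T)\le v(x)\le(b-a)/\cosh(cr)$, which bounds $r$. The case $z<1-T$ is symmetric.

Set $L=10^3R_0$. Let $\{x_i\}$ be a maximal $1$-separated subset of $\CC$, and put
$$
v_i=\vol(B_1(x_i)),\qquad e_i=\fint_{B_1(x_i)}e,\qquad B_i^*=B_{10L}(x_i).
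$$
We shall choose parameters $r_0,\delta,R,\Lambda,\kappa$ in this order, with $r_0\le\delta_0$, $R,\Lambda\ge L$ and $\kappa\le1/R$. \emph{From now on, $C$ and $c$ are independent of all of them.}

Call the index $i$ \emph{bad} if $e_i\ge\delta$. We take $\delta$ so small that bad indices exist. For $x\in\CC$, let $d(x)\in[0,+\infty]$ be the infimum of $\sum_k\dist(y_{k-1},y_k)$ over the finite chains of points of $\CC$, with steps at most $L$, that join some bad $x_i$ to $x$. Then
\begin{equation}\label{dlip}
d(x)\le d(x')+\dist(x,x')\qquad\text{if }x,x'\in\CC,\quad\dist(x,x')\le L .
\end{equation}
Fix $o\in M$ and let $\zeta=(1+\kappa\,\dist(\cdot,o))^{-2}$, which is in $L^2(M)$. Define
$$
h=\eta_R'(d)^2\zeta^2,\qquad\XX=\sum_iv_ih(x_i),\qquad\NN=\sum_{i\text{ bad}}v_i\zeta(x_i)^2 .
$$
Both sums are finite, and $\NN>0$. The next estimate says that the sheets issuing from the bad balls have quadratic area growth.

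\begin{proposition}\label{quad}
One can fix $\delta$ and $R_*$ so that $\XX\le C\NN$ for every $R\ge R_*$ and every $\kappa$ small enough in terms of $R$.
\end{proposition}

\begin{proof}
\textbf{Step 1: consequences of stability.} Let $\vp=\eta_R(d)\zeta$, $\vp_i=\vp(x_i)$ and $\YY=\sum_iv_ie_i\vp_i^2$. By \eqref{dlip}, $\vp$ and $h$ are comparable on $\CC\cap B_L(x_i)$ with their values at $x_i$, and
$$
|\nabla\vp|\le C\vp/R,\qquad|\nabla h|\le Ch/R,\qquad h\le C\vp^2/R^2,\qquad|\nabla\vp|^2\le\tfrac43h+16\kappa^2\vp^2 .
$$
If $x_j$ is a bad point nearest to $x_i$, then $\dist(x_i,x_j)\le d(x_i)$. Since $\zeta(x_i)\le(1+\dist(x_i,x_j))^2\zeta(x_j)$, we have $\vp_i^2\le R^8(1+d(x_i))^{-4}\zeta(x_j)^2$. By (F1),
$$
\sum_{d(x_i)\ge r}v_i\vp_i^2\le CR^8\NN/(1+r)\qquad\text{for }r\ge0 .
$$
In view of Lemma \ref{loc}(b), we can then choose $\Lambda$ large and $\kappa$ small, depending on $R$, so that for all regular values $t\in[-T,T]$
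\begin{equation}\label{far}
\int_{\Sigma_t\cap\{d>\Lambda\}}hs\le\NN,\qquad\kappa^2\int_\CC\vp^2\le\NN,\qquad(1+2\kappa\Lambda)^4\le1.05 .
\end{equation}

The function $\vp$ is the restriction to $\CC$ of a Lipschitz function, and $\vp+|\nabla\vp|\le C\zeta$ on $\CC$. By a cutoff argument and Lemma \ref{loc}(a), Proposition \ref{layer} applies to it. From (G1), Lemma \ref{loc}(a) and \eqref{P1},
\begin{equation}\label{Y}
\YY\le C\int_{\{|z|\le T\}}e\,\vp^2\le C\int_\CC|\nabla\vp|^2\le C(\XX+\NN).
\end{equation}
Separating the bad indices, we also have
\begin{equation}\label{e2}
\sum_iv_ie_i^2\vp_i^2\le\delta\YY+\NN .
\end{equation}

For regular values $t\in(-2T,2T)$, put $A(t)=\int_{\Sigma_t}hs$, and let $\bar A=\int\omega_1A$. By the divergence theorem,
$$
|A(t)-\bar A|\le\int_\CC\big(|\nabla h|+Ceh\big)\le C(\XX+\YY)/R .
$$
Writing $h=hs^2+he$ and using the coarea formula and (G1), we deduce
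\begin{equation}\label{XA}
\XX\le C\int_{\{|z|\le T\}}h\le C\bar A+\frac CR(\XX+\NN),\qquad\int\omega_2(z)h\le3\bar A+\frac CR(\XX+\NN).
\end{equation}
By Lemma \ref{loc}(a) and \eqref{e2}, the last integral in \eqref{P2} is at most $C(\delta+R^{-1})\YY+C\NN$. Therefore
\begin{equation}\label{upper}
\int\omega_1(t)\Big(\int_{\Sigma_t}V\vp^2\Big)\di t\le4\bar A+C(\delta+R^{-1})\XX+C\NN .
\end{equation}
The rest of the proof shows that, up to similar errors, the left-hand side is at least $5\bar A$.

\smallskip
\noindent\textbf{Step 2: a distance function on each level.} Let $\{y_j\}$ be a maximal $r_0$-separated subset of $M$, and let $U_j=B_{30r_0}(y_j)$. Denote by $F_t$ the union of those $U_j$ for which \eqref{maxf} fails at the level $t$. We apply the weak $(1,1)$ maximal inequality on $\R$ to the image under $z$ of the measure $Vs\,\di x$ on $U_j$. It shows that the failing levels of $U_j$ have measure at most $Cr_0^3\fint_{U_j}Vs$. Summing over $j$ and using Lemma \ref{loc}(a), we get $\int_\R\vol(F_t\cap B_i^*)\di t\le Cr_0^3e_iv_i$. Hence
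\begin{equation}\label{H}
H_i=\big\{t:\ \vol(F_t\cap B_i^*)>r_0^{5/2}v_i\big\}\qquad\text{satisfies}\qquad|H_i|\le Cr_0^{1/2}e_i .
\end{equation}

Fix a regular value $t\in[-T,T]$. Only indices with $d(x_i)<+\infty$ will be considered, since $\vp$ and $h$ vanish near the others. Call $i$ a \emph{source} if $d(x_i)\le L$ or $t\in H_i$. In the union over all sources of the sets $\Sigma_t\cap B_{R_0+1}(x_i)$, choose a maximal $1$-separated subset $Z$ for $\dist_{\Sigma_t}$. Define on $\Sigma_t$
$$
D=\min_{y\in Z}\big(d(y)+\dist_{\Sigma_t}(\cdot,y)\big).
$$
By \eqref{dlip}, $D\ge d$. We claim that the opposite inequality almost holds, in the sense that
\begin{equation}\label{exc}
\int_{\mathcal E\cap B_1(x_i)}s\le Cr_0^{1/4}v_i\quad\text{for all }i,\qquad\text{where }\ \mathcal E=\{D>1.04\,d+R_0+5\}.
\end{equation}

\smallskip
\noindent\textbf{Step 3: proof of \eqref{exc}.} Let $\varsigma=r_0^{5/4}$ and $S_i=B_{R_0}(x_i)\cap\{|z-t|<\varsigma\}$. Say that $y\in S_i$ is \emph{reached} if
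$$
D\le1.04\,d(x_i)+R_0+3\qquad\text{on }\Sigma_t\cap B_{C_1\varsigma}(y).
$$
We show, by induction on the integer part of $d(x_i)$, that the unreached points fill at most a fraction $Cr_0^{1/4}\le1/2$ of $S_i$. If $i$ is a source, all points are reached, because $D\le d+2$ on $\Sigma_t\cap B_{R_0+1}(x_i)$.

Suppose that $i$ is not a source. Follow an almost optimal chain for $d(x_i)$ backwards until its length first reaches $L$, and then move to a nearest point of the net. This gives an index $k$ with
$$
l=d(x_i)-d(x_k)\ge L-2,\qquad\dist(x_i,x_k)\le\min\{l+3,\ 2L+1\}.
$$
Since $i$ is not bad, Lemma \ref{loc}(a) gives $\int_{B_i^*}(e+|\nabla\di z|^2)\le C\delta v_i$. We take $\delta$ small in terms of $r_0$. Then the mean of $e$ is at most $\delta_0$ on each ball of radius at least $\varsigma$ inside $B_i^*$. Furthermore,
\begin{equation}\label{slab}
c\,\varsigma v_i\le\vol(S_i),\,\vol(S_k)\le C\varsigma v_i .
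\end{equation}
The lower bound follows from (G2) and from (F2), applied to $z-t$ truncated at $\pm\varsigma$. The upper bound follows from $1=s^2+e$, the coarea formula and Lemma \ref{loc}(b).

Call $(y,y')\in S_i\times S_k$ a \emph{good pair} if $y\notin F_t$ and some minimizing geodesic $\gamma$ from $y$ to $y'$ satisfies
$$
\mathrm{length}(\gamma\cap F_t)<r_0,\qquad\int_\gamma|\nabla\di z|\le\frac{\varsigma}{3L}.
$$
By (F3), \eqref{slab} and $t\notin H_i$, the fraction of pairs that are not good is at most
$$
C\,\frac{r_0^{5/2}}{\varsigma r_0}+C\,\frac{\sqrt\delta}{\varsigma^2}\le Cr_0^{1/4}.
$$
Consider a good pair. As $\gamma$ has length at most $3L$, we have $|z-t|\le2\varsigma$ along $\gamma$. By \eqref{open}, $\gamma$ lies within $2C_1\varsigma\le r_0/400$ of $\Sigma_t$. Each point of $\gamma$ belongs to some $B_{r_0}(y_j)$, and $U_j$ satisfies \eqref{maxf}, for otherwise $\gamma$ would run for a length at least $r_0$ in $F_t$. We cut $\gamma$ into at most $1+2\,\dist(y,y')/r_0$ arcs of length at most $r_0/2$, move the division points to $\Sigma_t$, and apply Lemma \ref{paths} to consecutive points. Each arc gains at most $r_0/100$ in length. So, for all $\bar y\in\Sigma_t\cap B_{C_1\varsigma}(y)$ and $\bar y'\in\Sigma_t\cap B_{C_1\varsigma}(y')$,
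$$
\dist_{\Sigma_t}(\bar y,\bar y')\le1.02\,\dist(y,y')+1\le1.02\,(l+3+2R_0)+1\le1.04\,l .
$$
Such a $\bar y'$ exists by \eqref{open}. Thus $y$ is reached if $y'$ is. By the inductive hypothesis, at least half of $S_k$ is reached. The unreached fraction of $S_i$ is then at most twice the fraction of pairs that are not good. This closes the induction, with no loss in the constant.

We now deduce \eqref{exc}. If $i$ is a source, then $\mathcal E\cap B_1(x_i)=\emptyset$. Otherwise, take a maximal disjoint family of balls of radius $\varsigma$ centered in $\mathcal E\cap B_1(x_i)$. They consist of unreached points of $S_i$, so their total volume is at most $Cr_0^{1/4}\varsigma v_i$. The doubled balls cover $\mathcal E\cap B_1(x_i)$, and Lemma \ref{loc}(b) gives \eqref{exc}.

\smallskip
\noindent\textbf{Step 4: conclusion.} On $\{d\le\Lambda\}\setminus\mathcal E$ we have $D<2\Lambda$ and $R+D\le1.04(R+d)$, whence $hs\le1.04^{10}\,\eta_R'(D)^2\zeta^2$. We apply Lemma \ref{needle} with $\lambda=1.05$, and we use \eqref{gauss} and $D\ge d$. On the rest of $\Sigma_t$ we use \eqref{far} and \eqref{exc}. Since $1.04^{10}\cdot1.05/8<1/5$, we obtain
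\begin{equation}\label{lower}
A(t)\le\frac15\int_{\Sigma_t}V\vp^2+Cr_0^{1/4}\XX+\NN+C\sum_{i\text{ source}}\vp_i^2\,\mathrm{area}(\Sigma_t\cap B_i^*).
\end{equation}
Let us integrate the last sum in $t$. By the coarea formula, the indices with $d(x_i)\le L$ contribute at most $C\NN$. For the others, we use $s\le2s^2+e^2$, Lemma \ref{loc} and \eqref{H}:
$$
\int_{H_i}\mathrm{area}(\Sigma_t\cap B_i^*)\,\di t=\int_{B_i^*\cap\{z\in H_i\}}s\le C\big(|H_i|+e_i^2\big)v_i\le C\big(r_0^{1/2}e_i+e_i^2\big)v_i .
$$
By \eqref{e2}, they contribute at most $C(r_0^{1/2}+\delta)\YY+C\NN$. Integrating \eqref{lower} against $\omega_1$ and using \eqref{Y} and \eqref{upper}, we arrive at
$$
\bar A\le\tfrac45\bar A+C\big(r_0^{1/4}+\delta+R^{-1}\big)\XX+C\NN .
$$
By Lemma \ref{loc}(b), $\bar A$ is finite. Together with \eqref{XA}, this gives $\XX\le C(r_0^{1/4}+\delta+R^{-1})\XX+C\NN$. It suffices to choose $r_0$, then $\delta$, and then $R_*^{-1}$ small.
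\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Suppose that $e\not\equiv0$, and fix $\delta,R_*$ as in Proposition \ref{quad}. For $n\ge1$, let $R_k=2^kR_*$ and
$$
\vp=\frac\zeta n\sum_{k=1}^n\eta_{R_k}(d).
$$
Since $|\eta_R'(r)|$ is comparable with $\min\{R^{-1},R^4r^{-5}\}$, the sum $\sum_k|\eta'_{R_k}(r)|$ is at most a constant times its largest term. Hence
$$
|\nabla\vp|^2\le\frac C{n^2}\sum_{k=1}^n\eta'_{R_k}(d)^2\zeta^2+C\kappa^2\eta_{R_n}(d)^2\zeta^2 .
$$
At bad points $\vp=\zeta$. Arguing as in \eqref{Y} and applying Proposition \ref{quad} to each $R_k$, for small $\kappa$ we get
$$
\delta\NN\le\sum_iv_ie_i\vp(x_i)^2\le C\int_\CC|\nabla\vp|^2\le C\Big(\frac1n+\kappa^2R_n^8\Big)\NN .
$$
We divide by $\NN$, and let first $\kappa\to0$ and then $n\to\infty$. This is a contradiction.

Therefore $e\equiv0$. By \eqref{boch}, $\nabla z$ is a parallel unit field. Its flow is an isometry from $N\times\R$ onto $M$, where $N=\Sigma_0$, and it identifies $z$ with $t$. So $N$ has non-negative curvature and $u=q(t)$. The energy bound follows from $q'\in L^2(\R)$ and the quadratic area growth of $N$.
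\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor}}]
It is shown in \cite{FMV} that every solution of $-\Delta u=u-u^3$ on $M$ has $|u|\le1$ and bounded gradient, and that $\langle\nabla u,X\rangle>0$ for a Killing field $X$ implies stability. We apply \cite[Theorem 1]{FMV} if $m=2$, Theorem \ref{main}(ii) if $m=3$, and Theorem \ref{example} if $m\ge4$.
\end{proof}

\section*{Appendix: examples in dimension at least four}

We use doubly warped products, of the kind employed by Kasue and Washio \cite{KW} to construct harmonic functions of linear growth.

\begin{proof}[\textbf{Proof of Theorem \ref{example}}]
Let $n=m-2\ge2$. For large $r$, the function $\sigma(r)=(r\log^{1+\eps}r)^{1/n}$ satisfies $0<\sigma'<\sigma/r<1$ and $-\sigma''/\sigma\ge cr^{-2}$. We can therefore modify it on a bounded interval so that it equals $\sin r$ near $0$, and
$$
0<\sigma'\le1,\qquad-\sigma''/\sigma\ge c\,(1+r^2)^{-1}\qquad\text{on }(0,+\infty).
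$$
Since $\sigma^{-n}$ is integrable at infinity, we may define
$$
h_0(r)=\int_r^\infty\sigma(\tau)^{-n}\int_0^\tau\sigma(\varrho)^n\exp(-\varrho^2)\,\di\varrho\,\di\tau .
$$
This is a smooth, bounded radial function with $h_0''+n(\sigma'/\sigma)h_0'=-\exp(-r^2)$. Moreover $-C/r\le h_0'\le0$ and $\sigma'/\sigma\le1/r$, so $|h_0''|\le C(1+r^2)^{-1}$. Let $h=1+\lambda h_0$, and endow $M=\R^{n+1}\times\R$ with the complete metric
$$
\di r^2+\sigma(r)^2\langle\,,\rangle_{\mathbb S^n}+h(r)^2\di t^2 .
$$
The eigenvalues of its Ricci tensor are
$$
-n\frac{\sigma''}\sigma-\frac{h''}h,\qquad-\frac{\sigma''}\sigma+(n-1)\frac{1-\sigma'^2}{\sigma^2}-\frac{\sigma'h'}{\sigma h},\qquad\frac{\lambda\exp(-r^2)}h .
$$
For small $\lambda>0$ they are positive, and $1\le h\le2$. The field $X=\partial_t$ is Killing.

Let $f(u)=u-u^3$ and $q(t)=\tanh(t/\sqrt2)$. Since $-\Delta q(kt)=k^2h^{-2}f(q(kt))$, on $\{t>0\}$ the function $q(t)$ is a subsolution and $q(2t)$ is a supersolution. Put $u_0=q(t)$, and let $u_{j+1}$ be the bounded solution of
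$$
(2-\Delta)u_{j+1}=3u_j-u_j^3\qquad\text{on }M .
$$
By the Omori--Yau maximum principle, $2-\Delta$ obeys the comparison principle for bounded functions, both on $M$ and on $\{t>0\}$. It commutes with translations and reflections in $t$, and $3u-u^3$ is odd and increasing on $[-1,1]$. By induction, each $u_j$ is odd and non-decreasing in $t$, and
$$
q(t)\le u_j\le u_{j+1}\le q(2t)\qquad\text{for }t>0 .
$$
The limit $u$ solves $-\Delta u=f(u)$. The function $\partial_tu\ge0$ is a non-zero solution of the linearized equation, so it is positive and $u$ is stable. Finally, (F6) gives $|\nabla u|\le(1-u^2)/\sqrt2\le q'(t)$, whence
$$
\int_{B_R}|\nabla u|^2\di x\le C\int_0^R\sigma^n\di r=O(R^2\log^{1+\eps}R).
$$
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bu} P. Buser, \emph{A note on the isoperimetric constant}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).
\bibitem{CFFFS} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon and J. Serra, \emph{Stable solutions of the Allen--Cahn equation in dimension three are one-dimensional}, arXiv:2609.30194.
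\bibitem{CFFS} H. Chan, X. Fern\'andez-Real, A. Figalli and J. Serra, \emph{Global stable solutions to the free boundary Allen--Cahn and Bernoulli problems in 3D are one-dimensional}, J. Amer. Math. Soc. (2026).
\bibitem{CC} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).
\bibitem{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).
\bibitem{CY} S. Y. Cheng and S. T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. 28 (1975).
\bibitem{Da} E. N. Dancer, \emph{Finite Morse index and linearized stable solutions on bounded and unbounded domains}, Proceedings of the ICM 2010.
\bibitem{FMV} A. Farina, L. Mari and E. Valdinoci, \emph{Splitting theorems, symmetry results and overdetermined problems for Riemannian manifolds}, Comm. Partial Differential Equations 38 (2013); arXiv:1210.5720.
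\bibitem{FO} A. Farina and J. Oc\'ariz, \emph{Splitting theorems on complete Riemannian manifolds with nonnegative Ricci curvature}, arXiv:2001.02468.
\bibitem{KW} A. Kasue and T. Washio, \emph{Growth of equivariant harmonic maps and harmonic morphisms}, Osaka J. Math. 27 (1990).
\bibitem{LLW} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei and K. Wu, \emph{Stable De Giorgi conjecture of the Allen--Cahn equation in $\R^3$}, arXiv:2609.21680.
\bibitem{OAI} OpenAI, \emph{A positive resolution of De Giorgi's conjecture in dimension eight}, preprint (2026), github.com/openai/math.
\bibitem{Po} A. V. Pogorelov, \emph{On the stability of minimal surfaces}, Soviet Math. Dokl. 24 (1981).
\bibitem{RR} A. Ratto and M. Rigoli, \emph{Gradient bounds and Liouville's type theorems for the Poisson equation on complete Riemannian manifolds}, Tohoku Math. J. 47 (1995).
\bibitem{SC} L. Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. 36 (1992).
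\bibitem{SY} R. Schoen and S. T. Yau, \emph{Complete three-dimensional manifolds with positive Ricci curvature and scalar curvature}, in Seminar on Differential Geometry, Ann. of Math. Stud. 102 (1982).
\bibitem{WW} K. Wang and J. Wei, \emph{Second order estimate on transition layers}, Adv. Math. 358 (2019).
\end{thebibliography}

\end{document}
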